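\documentclass[aps,prd,preprint,groupedaddress]{revtex4-1}
\usepackage{amsmath,amsthm,amsfonts}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\ep}{\epsilon}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ret}{\Box_{\mathrm{Ret}}^{-1}}
\DeclareMathOperator*{\FP}{FP}
\DeclareMathOperator{\Pf}{Pf}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}
\begin{document}
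\title{Post-Newtonian approximation for isolated systems by matched asymptotic expansions: validity to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The matching of near-zone and far-zone expansions, developed by Poujade \& Blanchet and corrected by Dixon, generates the post-Newtonian series of an isolated system to any order. The series is formal. For asymptotically flat, radiating spacetimes, expansions of exact solutions have been established only up to the first or second post-Newtonian order.

This paper proves that the matched series, including its logarithmic and tail terms, is asymptotic to an exact solution at every order. For a smooth, bounded, past-stationary source the relaxed field equations are shown to have an exact solution, with error bounds for both expansions in overlapping regions. The matching condition and the finite-part prescription are derived, not assumed.

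The result is then extended to the full Einstein--Euler equations. Every smooth Newtonian motion of polytropic bodies of Makino type, on a closed time interval, is the limit of exact asymptotically flat solutions that have the matched expansion to all orders. The quadrupole formula follows for these solutions, with a bound on its error.
\end{abstract}
\maketitle

\section{Introduction}
The post-Newtonian expansion of the field of an isolated system holds only in the near zone, so the absence of incoming radiation has to be imposed on it from outside. Poujade \& Blanchet \cite{PB} showed how to do this at every order, by matching to the multipolar post-Minkowskian field of Blanchet \& Damour \cite{BD86,B98}. Blanchet, Faye \& Nissanke \cite{BFN} recast the result in terms of expanded retarded integrals. Dixon \cite{Dixon} found that two inequivalent regularizations of the iterated Poisson integral had been identified in \cite{PB}, and gave a corrected algorithm in equations (7.1)--(7.4) of his paper. Hartong \& Musaeus \cite{HM} have since carried the method to other gauges. A review is given in \cite{B24}.

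All of this work concerns formal series. It supposes that a family of solutions exists and that the family has two expansions of the required form. Dixon's explanation of why the match must be exact rests on the same supposition, and no bound on the error is obtained.

The rigorous theory stops at much lower order. Futamase \& Schutz \cite{FS} argued that the approximations are asymptotic, and Rendall \cite{R92} gave a precise definition and showed that a power series with asymptotically flat coefficients is obstructed at low order. Existence of the Newtonian limit was proved by Rendall \cite{R94} for Vlasov matter and by Oliynyk \cite{O07} for fluids. Oliynyk \cite{O09} reached the first post-Newtonian order, and an extension to the second is indicated in \cite{OS}. He also obtained expansions to arbitrary order on a spatial torus \cite{O10}, remarking there that initial data suitable for arbitrary order did not seem to be available in the asymptotically flat case. As far as I know, no existence result covers the orders at which radiation reaction, logarithms \cite{AKKM} and tails \cite{BD88} enter the field of an isolated system.

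The present paper covers all orders. Theorem \ref{thm1} treats the problem considered in \cite{Dixon}, namely the relaxed field equations with a given source. It shows that an exact solution exists and that the corrected algorithm gives its asymptotic expansion, with error bounds. Theorem \ref{thm2} removes the assumption of a given source. It constructs exact solutions of the full Einstein--Euler equations whose metric and matter variables have the matched expansion to all orders.

Several of the tools are borrowed. The functions of Section \ref{PM} are polyhomogeneous in the sense of Melrose \cite{Mel}, and Lemma \ref{lemSAL} is a form of the singular asymptotics lemma \cite{BS,GG}. The plan of building a two-scale formal solution and then correcting it has been used by Hintz \cite{Hin} for a different singular limit of the Einstein equations. The fluid variable is due to Makino \cite{Mak,R92f}, and the constraints are solved by a variant of the method of Lottermoser \cite{Lot}.

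\section{Preliminaries and notation\label{prelim}}
The notation follows \cite{Dixon} where possible. Greek indices run from 0 to 3 and Latin indices from 1 to 3. The letter $L$ stands for $l$ spatial indices and a hat for the symmetric trace-free part. Put $r=|\bx|$, $\bn=\bx/r$, $y=|\by|$ and
\begin{equation}
\ep:=1/c,\qquad \lambda:=\log\ep,\qquad \partial_0=\ep\,\partial_t,\qquad \Box=\triangle-\ep^2\partial_t^2 .
\end{equation}
The symbol $\partial h$ denotes all four derivatives $\partial_\mu h$, while $\nabla h$ denotes the spatial ones. With a Greek index, $\nabla_\mu$ is the covariant derivative. Only times $t\le t_*$ are considered, where $t_*>0$ is arbitrary but fixed. A function is \emph{past-stationary} if it is independent of $t$ for $t\le-1$.

Let $\gog^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu}=\eta^{\mu\nu}+h^{\mu\nu}$ and $Z^\nu:=\partial_\mu h^{\mu\nu}$. Let $*$ denote a bilinear expression whose coefficients are analytic functions of $h$ near $h=0$. The Landau--Lifshitz form of the Einstein tensor is
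\begin{equation}\label{LL}
2|g|G^{\mu\nu}=\partial_{\rho\sigma}(\gog^{\rho\sigma}\gog^{\mu\nu}-\gog^{\rho\mu}\gog^{\sigma\nu})+\partial h*\partial h
=\Box h^{\mu\nu}-\Lambda^{\mu\nu}+E^{\mu\nu},
\end{equation}
where
\begin{align}
\Lambda^{\mu\nu}&=-h^{\rho\sigma}\partial_{\rho\sigma}h^{\mu\nu}+Q^{\mu\nu},\qquad Q=\partial h*\partial h,\\
E^{\mu\nu}&=\gog^{\mu\nu}\partial_\rho Z^\rho-\gog^{\rho\mu}\partial_\rho Z^\nu-\gog^{\rho\nu}\partial_\rho Z^\mu+\partial h*Z .\label{E}
\end{align}
The explicit form of $\Lambda$ is (1.4) of \cite{PB}. With $S^{\mu\nu}:=\ep^2T^{\mu\nu}$, the relaxed field equations are
\begin{equation}\label{relax}
\Box h^{\mu\nu}=\cN^{\mu\nu}(h):=16\pi G\ep^2|g|S^{\mu\nu}+\Lambda^{\mu\nu}=:\frac{16\pi G}{c^4}\,\tau^{\mu\nu}.
\end{equation}
A solution with $Z=0$ satisfies the Einstein equations. For any solution, \eqref{LL} and the Bianchi identity give
\begin{equation}\label{gauge}
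\gog^{\rho\sigma}\partial_{\rho\sigma}Z^\nu=16\pi G\ep^2|g|\nabla_\mu S^{\mu\nu}+\partial h*\partial Z+(\partial^2h+\partial h*\partial h)*Z .
\end{equation}

Estimates refer to the limit $\ep\to0$. The constants $C$ and the integers $P$ in them are independent of $\ep$ but may change from line to line. A quantity is $\cO(\ep^\infty)$ if it is $\cO(\ep^N)$ for every $N$. The coefficients of a series $\sum\ep^nf_n$ are always allowed to be polynomials in $\lambda$. The relation $f\sim\sum\ep^nf_n$ means that, for every $N$, the difference $f-\sum_{n<N}\ep^nf_n$ and each of its derivatives in $(\bx,t)$ is uniformly $\cO(\ep^N|\lambda|^P)$.

A source will be called \emph{admissible} if
\begin{equation}\label{adm}
S^{\mu\nu}\sim\sum_{n\ge0}\ep^nS_n^{\mu\nu},
\end{equation}
where $S$ and the $S_n$ are smooth, symmetric and past-stationary, and vanish for $r\ge a$ with $a$ fixed.

Finite-part integrals are written
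\begin{equation}
\Pf\!\int\dif^3\by\,f:=\FP_{B=0}\int\dif^3\by\,(y/r_0)^Bf .
\end{equation}
As in \cite{Dixon}, the range is split at a sphere, each part is continued analytically in $B$, and the coefficient of $B^0$ is taken in the sum. The retarded integral is denoted by $\Ret$, and its finite part by $\widetilde{\Ret}$.

\section{The post-Minkowskian expansion\label{PM}}
The field varies on two scales, $r\sim1$ and $r\sim1/\ep$. To describe both at once, put $\bX=\ep\bx$ and
\begin{equation}
\xi=(1+r^2)^{-1/2},\qquad\bo=\xi\bx,\qquad\zeta=\ep/\xi .
\end{equation}
Then $(\ep,\bX)=\zeta(\xi,\bo)$, so these are polar coordinates on the half-space $\ep\ge0$ of the variables $(\ep,\bX)$. They range over the manifold with corners
\begin{equation}
\mathcal{Q}=\{\zeta\ge0,\ \xi\ge0,\ \xi^2+|\bo|^2=1\}.
\end{equation}
The face $\zeta=0$ is the near zone and the face $\xi=0$ is the wave zone. Smooth coordinates on $\mathcal{Q}$ are $(\bx,\ep)$ where $\xi>0$, and $(\bX,\ep)$ where $\zeta>0$. Where $\bx\ne0$ one may use
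\begin{equation}\label{corner}
X=\ep r,\qquad s=1/r,\qquad\bn ,
\end{equation}
and the two faces meet in the corner $X=s=0$.

Consider polynomials in $\lambda$ and $\log\xi$. Let $\cB_{\rm s}$ consist of those whose coefficients are smooth functions of $(\xi,\bo)$ alone, up to and including $\xi=0$. Let $\cB_{\rm d}$ consist of those whose coefficients are smooth on $\mathcal{Q}\times(-\infty,t_*]$ and vanish for $t\le-1$. Then $\cB:=\cB_{\rm s}+\cB_{\rm d}$ is an algebra. The two parts of $f\in\cB$ will be called stationary and dynamic, and the latter is written $f^{\rm d}$. Since
\[
\partial_i\xi=-\xi^2\omega_i,\quad\partial_i\omega_j=\xi(\delta_{ij}-\omega_i\omega_j),\quad\partial_i\zeta=\xi\zeta\omega_i,\quad\partial_0=\xi\zeta\partial_t,
\]
each $\partial_\mu$ maps $\xi^k\cB$ into $\xi^{k+1}\cB$. The property that makes this class useful is
\begin{equation}\label{map}
\Ret(\xi^3\cB)\subset\xi\cB ,
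\end{equation}
which is Lemma \ref{lemRet} of Appendix \ref{appA}. The integral here is the ordinary convergent one.

Substitute \eqref{adm} and the series $\sum_{n\ge2}\ep^nh_{(n)}$ into $\cN$, and expand in powers of $h$. Let $\cN_{(n)}$ be the coefficient of the explicit power $\ep^n$, with $\partial_\mu$ and $h_{(j)}$ counted as being of order zero. It involves $S_j$ and $h_{(j)}$ only for $j\le n-2$, so the equations
\begin{equation}\label{iter}
h_{(n)}=\Ret\cN_{(n)}
\end{equation}
are a recursion. Each term of $\cN_{(n)}$ either has bounded spatial support, or has at least two factors $h_{(j)}$ and two derivatives. Induction with \eqref{map} therefore gives
\begin{equation}
\cN_{(n)}\in\xi^4\cB,\qquad h_{(n)}\in\xi\cB .
\end{equation}

By causality the dynamic parts vanish for $r\ge a+(t+1)/\ep$, so $\zeta$ is bounded on their support. It follows that the partial sum $h^{[N]}:=\sum_{n<N}\ep^nh_{(n)}$ has a residual
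\begin{equation}\label{resid}
e_N:=\Box h^{[N]}-\cN(h^{[N]})=\cO\big(\ep^N\xi^4(|\lambda|+|\log\xi|)^P\big)
\end{equation}
throughout space. The same bound holds for each derivative of $e_N$.

\section{The post-Newtonian and multipole expansions\label{PN}}
Every $f\in\cB$ has two expansions in $\ep$. Taylor expansion of its coefficients in $\zeta=\ep/\xi$, at fixed $(\xi,\bo)$, gives the \emph{post-Newtonian expansion}
\[
\bar f=\sum\ep^n\bar f_n(\bx,t).
\]
Taylor expansion in $s=\ep/X$, at fixed $(X,\bn)$, gives the \emph{exterior expansion}
\[
f_\ext=\sum\ep^nf_{\ext,n}(\bX,t),\qquad\bX\ne0 .
\]
Both operations commute with products and derivatives. For $f\in\xi\cB$ and $\ep r\le X_0$, with $X_0$ any constant, Taylor's theorem gives
\begin{equation}\label{taylor}
\Big|f-\sum_{n<N}\ep^n\bar f_n\Big|\le C\xi\zeta^N|\lambda|^P,\qquad
\Big|f-\sum_{n<N}\ep^nf_{\ext,n}\Big|\le Cr^{-N}|\lambda|^P ,
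\end{equation}
the second for $r\ge1$.

The expansion of $\bar f$ as $r\to\infty$ and the expansion of $f_\ext$ as $X\to0$ are both the double Taylor series at the corner. They are therefore identical. This is the matching condition of \cite{PB,Dixon}, which here is a consequence of \eqref{map}.

Define $\bar h$ and $h_\ext$ by expanding each term of $\sum\ep^nh_{(n)}$ and collecting powers of $\ep$, and define $\bar\tau$ and $\tau_\ext$ in the same way. Each power receives finitely many contributions. The series $\bar h$ starts at $\ep^2$ and solves \eqref{relax} formally. The series $h_\ext$ starts at $\ep^3$ and solves the same equations with $S=0$.

\section{Matching\label{match}}
It will now be shown that $\bar h$ and $h_\ext$ are the series produced by the matching algorithm. For $f\in\xi^3\cB$ define
\begin{align}
\widetilde{\mathcal{I}^{-1}}[\bar f]&:=-\frac1{4\pi}\sum_{k\ge0}\ep^{2k}\partial_t^{2k}\Pf\!\int\dif^3\by\,\frac{|\bx-\by|^{2k-1}}{(2k)!}\,\bar f(\by,t),\label{inst}\\
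F_L[f](t)&:=\sum_{j\ge0}\ep^{2j}\partial_t^{2j}\Pf\!\int\dif^3\by\;y_{L,j}\,\bar f(\by,t),\\
R_L[f](t)&:=\Pf\!\int\dif^3\by\;\hat y_L\int_1^\infty\dif z\,\gamma_l(z)\,f^{\rm d}_\ext(\by,t-\ep yz),\label{RL}
\end{align}
where
\[
y_{L,j}=\frac{(2l+1)!!\;y^{2j}\hat y_L}{(2j)!!\,(2l+2j+1)!!},\qquad
\gamma_l(z)=(-1)^{l+1}\frac{(2l+1)!!}{2^l\,l!}(z^2-1)^l .
\]
For functions $A_L(t)$, let $\cW[A_L]$ denote the Taylor expansion in $\bx$ of
\begin{equation}
\sum_{l\ge0}\frac{(-1)^l}{l!}\,\hat\partial_L\left\{\frac{A_L(t-\ep r)-A_L(t+\ep r)}{2r}\right\}.
\end{equation}
The claim is that $\phi=\Ret f$ has the expansions
\begin{align}
\bar\phi&=\widetilde{\mathcal{I}^{-1}}[\bar f]-\frac1{4\pi}\cW\big[F_L[f]+R_L[f]\big],\label{near}\\
\phi_\ext&=\widetilde{\Ret}[f_\ext]-\frac1{4\pi}\sum_{l\ge0}\frac{(-1)^l}{l!}\,\hat\partial_L\left\{\frac{F_L[f](t-\ep r)}{r}\right\}.\label{far}
\end{align}
The expansions exist by \eqref{map}, so it is enough to find their coefficients at each point. Write
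\[
\phi=-\frac1{4\pi}\int\dif^3\by\,J,\qquad J:=\frac{f(\by,t-\ep|\bx-\by|)}{|\bx-\by|}.
\]

For stationary $f$, equation \eqref{near} reduces to the convergent Poisson integral. Suppose then that $f$ is dynamic, and fix $(\bx,t)$. On a bounded range of $\by$ the integrand can be expanded in $\ep$ under the integral sign. For large $y$ put $\bY=\ep\by$, $s=1/y$ and $\bn'=\by/y$, so that
\[
|\bx-\by|=|\bn'-s\bx|/s,\qquad\ep|\bx-\by|=Y|\bn'-s\bx| .
\]
Thus $J$ is a polynomial in $\lambda$ and $\log y$ whose coefficients are smooth in $(Y,s,\bn')$. They vanish for large $Y$, because $f=0$ for $t\le-1$.

Separate the two ranges by a smooth cutoff and integrate over angles. Lemma \ref{lemSAL} of Appendix \ref{appB} then shows that the expansion of $\int J$ is the sum of two series of finite-part integrals.

The first series comes from expanding $J$ at fixed $\by$. This replaces $f$ by $\bar f$ and expands the retardation. The even terms in the retardation give \eqref{inst}, and the odd terms give the $F_L$ term of \eqref{near} by Lemma \ref{lemK}(b). The second series comes from expanding $J$ at fixed $\bY$. This replaces $f$ by $f_\ext$ and expands the kernel in powers of $\bx$, which gives the $R_L$ term by Lemma \ref{lemK}(a). Hence \eqref{near} holds.

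For \eqref{far}, fix $(\bX,t)$ with $\bX\ne0$. The kernel is now $\ep/|\bX-\bY|$ and the retardation is $|\bX-\bY|$. Use a smooth cutoff to separate the ranges $Y\le X/2$ and $Y\ge X/4$. Lemma \ref{lemSAL} applies to the first. On the second, the expansion at fixed $\bY$ can be integrated term by term, since a dynamic integrand has bounded support in $\bY$ and a stationary one is $\cO(Y^{-4}\log^PY)$. The expansion at fixed $\bY$ gives the first term of \eqref{far}. The expansion at fixed $\by$ gives the second, by Lemma \ref{lemK}(c).

Applying these results to \eqref{iter} and summing over $n$ gives
\begin{align}
\bar h^{\mu\nu}&=\frac{16\pi G}{c^4}\,\widetilde{\mathcal{I}^{-1}}[\bar\tau^{\mu\nu}]-\frac{4G}{c^4}\,\cW\big[F_L[\tau^{\mu\nu}]+R_L[\tau^{\mu\nu}]\big],\label{hnear}\\
h_\ext^{\mu\nu}&=\widetilde{\Ret}[\Lambda^{\mu\nu}(h_\ext)]-\frac{4G}{c^4}\sum_{l\ge0}\frac{(-1)^l}{l!}\,\hat\partial_L\left\{\frac{F_L[\tau^{\mu\nu}](t-r/c)}{r}\right\}.\label{hfar}
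\end{align}
Equation \eqref{hnear} is the algorithm (7.1)--(7.4) of \cite{Dixon}, and \eqref{hfar} is equation (4.11) of that paper with the moments (6.19). The operator \eqref{inst} takes a single finite part of each generalized Poisson integral, which is the form that Dixon showed to be required. Neither left hand side involves $r_0$.

One point of interpretation is fixed by the derivation. The integrand of $R_L$ is the exterior source itself, as in (5.4) of \cite{Dixon} and (2.19) of \cite{BFN}. It cannot be replaced by its re-expansion about $r=0$, as the notation of (7.4) of \cite{Dixon} might suggest. A dynamic source supported in $X\ge1$ has a vanishing re-expansion, but in general has $R_L\ne0$.

At fixed $\bX$ the $l$th term of \eqref{hfar} carries a factor $\ep^{l+1}$, and $\widetilde{\Ret}$ commutes with rotations. By induction, each coefficient of $h_\ext$ is therefore a finite sum of spherical harmonics. So $h_\ext$ is a multipole expansion, and no truncation in $l$ has to be imposed.

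\section{Error estimates\label{err}}
Let $\|\cdot\|_k$ be the norm of the Sobolev space $H^k(\mathbb{R}^3)$, with $k\ge3$. To allow for the $1/r$ decay of the field, let $\cD^k$ be the space of $\psi\in L^6$ with $\nabla\psi\in H^k$, normed by $\|\nabla\psi\|_k$. The Sobolev inequalities give
\begin{equation}\label{sob}
\|\psi\|_{L^\infty}+\|\psi\|_{L^6}\le C\|\nabla\psi\|_k,\qquad\|\psi w\|_j\le C\|\nabla\psi\|_k\|w\|_j\quad(j\le k).
\end{equation}
Give the space $\triangle\cD^k$ the norm $\|\nabla\triangle^{-1}w\|_k$. It contains, continuously, the divergences of $H^k$ vector fields and the space $L^{6/5}\cap H^{k-1}$. In particular it contains the product of any two $H^k$ functions.

\begin{thm}\label{thm1}
Let $S$ be admissible. For all sufficiently small $\ep$, equation \eqref{relax} has a smooth past-stationary solution $h$ on $t\le t_*$, with $h(t)\in\cD^k$ for every $k$. It is the only such solution whose stationary value lies in a certain fixed ball about the origin of $\cD^3$. For all $N\ge3$ and all $j$ and $k$,
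\begin{equation}\label{main}
\sup_{t\le t_*}\big\|\partial\,\partial_t^j(h-h^{[N]})\big\|_k=\cO(\ep^N|\lambda|^P).
\end{equation}
For any constant $X_0$, the series \eqref{hnear} and \eqref{hfar} satisfy
\begin{align}
\Big|h-\sum_{n<N}\ep^n\bar h_n\Big|&\le C\,\frac{(1+r)^{N-3}}{c^N}\,(\log c)^P&&\text{for }0\le r\le X_0c,\label{bnear}\\
\Big|h-\sum_{n<N}\ep^nh_{\ext,n}\Big|&\le C\,\frac{(\log c)^P}{c^2\,r^{N-2}}&&\text{for }1\le r\le X_0c .\label{bfar}
\end{align}
These two bounds hold also for each derivative in $(\bx,t)$.
\end{thm}

\begin{proof}
Consider first $t\le-1$. For a stationary field,
\[
\Lambda=-\partial_i(h^{ij}\partial_jh)+\nabla h*\nabla h .
\]
On the ball of radius $\delta$ in $\cD^k$, the map $\cN:\cD^k\to\triangle\cD^k$ therefore has Lipschitz constant at most $C(\delta+\ep)$, and $\cN(0)=\cO(\ep)$. So $\triangle^{-1}\cN$ is a contraction of a fixed small ball, with constant $1/2$. Its fixed point is the stationary solution. The distance of the fixed point from $h^{[N]}$ is at most $2\|\nabla\triangle^{-1}e_N\|_k$, which is $\cO(\ep^N|\lambda|^P)$ by \eqref{resid}.

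Now evolve these data from $t=-1$. The equations are quasilinear wave equations for $h-h(-1)\in H^{k+1}$. By the standard theory of symmetric hyperbolic systems \cite{Kato}, they have a unique local solution, which continues as long as $\|\partial h\|_k$ stays small. The difference $\psi=h-h^{[N]}$ satisfies $\gog^{\rho\sigma}\partial_{\rho\sigma}\psi=f$, with
\[
f=-\psi^{\rho\sigma}\partial_{\rho\sigma}h^{[N]}+Q(h)-Q(h^{[N]})+16\pi G\ep^2\big(|g|-|g^{[N]}|\big)S-e_N .
\]
The $H^k$ norms of $\partial h^{[N]}$ and $\partial^2h^{[N]}$ are $\cO(\ep^2|\lambda|^P)$. As long as $\|\partial\psi\|_k\le\ep$, it follows from \eqref{sob} that
\[
\|f\|_k\le C\ep\|\partial\psi\|_k+\|e_N\|_k .
\]
Lemma \ref{lemE} of Appendix \ref{appC} and Gronwall's inequality then give $\|\partial\psi\|_k=\cO(\ep^{N-1}|\lambda|^P)$. For $N\ge3$ and small $\ep$ this is less than $\ep/2$. The assumed bound is therefore never reached, and the solution exists up to $t_*$.

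The solutions obtained for different $k$ and $N$ agree, by uniqueness. The solution for $k=3$ is smooth, by elliptic regularity and the persistence of regularity, so the range of $\ep$ for which it exists does not depend on $k$.

The equation for $\psi$ bounds its higher time derivatives at the cost of a fixed power of $\ep$ for each. All such losses are recovered by using a larger $N$ and noting that $\|\partial\partial_t^jh_{(n)}\|_k=\cO(|\lambda|^P)$. This proves \eqref{main}, and \eqref{sob} turns it into a uniform pointwise bound.

Finally, apply \eqref{taylor} to $h_{(n)}$ at order $N-n$, for $2\le n\le N$. The term $\ep^nh_{(n)}$ leaves errors of size $\ep^N\xi^{1+n-N}$ and $\ep^nr^{n-N}$ respectively, up to logarithms. In the stated ranges these are largest, up to a constant factor, for $n=2$. The remainder $h-h^{[N+1]}$ is smaller still, which gives \eqref{bnear} and \eqref{bfar}. Derivatives are treated in the same way, since they preserve $\xi\cB$.
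\end{proof}

On any range $c^{\delta}\le r\le c^{1-\delta}$ with $0<\delta<1/2$, both errors can be made smaller than any given power of $1/c$ by increasing $N$. The two expansions thus have a common region of validity.

\section{Self-gravitating fluids\label{fluid}}
In a physical system the source is not given, since it must move in the field that it generates. Take a perfect fluid with
\begin{equation}
T^{\mu\nu}=(\varrho c^2+p)u^\mu u^\nu+pg^{\mu\nu},\qquad\varrho=\alpha^m,\qquad p=K\alpha^{m+2},
\end{equation}
where $u^\mu u_\mu=-1$, $K>0$ and $m$ is a positive integer. The adiabatic index is $1+2/m$. Put $u^i=\ep v^i$, $W=(\alpha,v^i)$ and $\beta=(m+2)K$. The Newtonian equations are
\begin{equation}\label{newt}
m(\partial_t+v\cdot\nabla)\alpha+\alpha\,\mathrm{div}\,v=0,\qquad
(\partial_t+v\cdot\nabla)v+\beta\alpha\nabla\alpha=\nabla U[\alpha^m],
\end{equation}
where $U[\sigma]:=-4\pi G\triangle^{-1}\sigma$. They have a smooth local solution for any smooth compactly supported data \cite{Mak}, which may describe any number of bodies.

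\begin{thm}\label{thm2}
Let $W_0=(\alpha_0,v_0)$ be smooth on $0\le t\le t_*$, with $\alpha_0\ge0$ of compact support. Suppose that it satisfies \eqref{newt} near that support, and has positive mass and zero total momentum. Then for all sufficiently small $\ep$ there is a smooth solution $(h,W)$ of the full Einstein--Euler equations on $\mathbb{R}^3\times[0,t_*]$, in harmonic coordinates and with $h(t)\in\cD^k$ for every $k$, that has the following properties.
\begin{enumerate}
\item[(i)] At $t=0$, $\alpha=\alpha_0$, and within the fluid $v=v_0+V(\ep)$ for a constant vector $V(\ep)\to0$.
\item[(ii)] The fluid variables have an expansion $W\sim\sum_{n\ge0}\ep^nW_n$, whose first term is the given solution within the fluid.
\item[(iii)] There is an admissible source $S^*$, with corresponding solution $h^*$ from Theorem \ref{thm1}, such that $S-S^*$, $h-h^*$ and all their derivatives are uniformly $\cO(\ep^\infty)$ on $\mathbb{R}^3\times[0,t_*]$.
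\end{enumerate}
In particular $h$ obeys \eqref{bnear} and \eqref{bfar} for every $N\ge3$, with the series \eqref{hnear} and \eqref{hfar} built from $S^*$.
\end{thm}

The source $S^*$ supplies the fluid with a past history, on which the tail terms depend. The vector $V$ is the velocity correction needed for that history to start from rest. The proof occupies the five steps below.

\emph{Step 1: the fluid equations.} With $q=1+\ep^2K\alpha^2$,
\begin{equation}\label{div}
\nabla_\mu S^{\mu\nu}=\alpha^{m-1}u^\nu\big[m\,u^\mu\partial_\mu\alpha+q\alpha\nabla_\mu u^\mu\big]
+\alpha^m\big[q\,u^\mu\nabla_\mu u^\nu+\ep^2\beta\alpha(g^{\mu\nu}+u^\mu u^\nu)\partial_\mu\alpha\big].
\end{equation}
The normalization makes $u^\mu$ a smooth function of $(\ep v,h)$. The vectors $e_i^\mu=\partial u^\mu/\partial(\ep v^i)$ span the space orthogonal to $u$, and $\nabla_\mu u^\nu-\ep e_i^\nu\partial_\mu v^i$ is linear in $\partial h$. Put
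\[
D=u^0\partial_t+v^i\partial_i,\qquad D_i=\partial_i+\ep e_i^0\partial_t,\qquad e_{ij}=g_{\mu\nu}e_i^\mu e_j^\nu .
\]
Multiply the first bracket of \eqref{div} by $\beta/(q\ep)$, and contract the second with $\ep^{-2}e_{i\nu}$. The two brackets vanish if and only if
\begin{equation}\label{euler}
\frac{m\beta}{q}D\alpha+\beta\alpha D_iv^i=\ep^{-1}\alpha\,b\cdot\partial h,\qquad
q\,e_{ij}Dv^j+\beta\alpha D_i\alpha=\ep^{-2}b_i\cdot\partial h .
\end{equation}
This system is symmetric hyperbolic for small $\ep$ and $h$. Its coefficients, including $b$ and $b_i$, are smooth in $(\ep,W,h)$ down to $\ep=0$. At $\ep=0$ and $h=0$, the expression $-b_i\cdot\partial h$ is the linearized Christoffel symbol
\begin{equation}\label{chr}
\Gamma^i_{00}=\tfrac14\partial_i(h^{00}+h^{jj})+\partial_0h^{0i}.
\end{equation}

The velocity outside the fluid has no physical meaning, so it may be cut off. Alter $v_0$ away from the support of $\alpha_0$ so that it has compact support. Multiply the right hand sides of \eqref{euler} by a compactly supported function $\chi(\bx)$ that equals 1 near the support of $\alpha_0$. Add to the second right hand side the fixed term
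\[
\mathsf{k}=(\partial_t+v_0\cdot\nabla)v_0+\beta\alpha_0\nabla\alpha_0-\chi\nabla U[\alpha_0^m],
\]
which vanishes near that support. The result has the form
\begin{equation}\label{sys}
A^0\partial_tW+A^i\partial_iW=\ep^{-2}\chi\,\mathsf{B}\cdot\partial h+(0,\mathsf{k}),
\end{equation}
and coincides with \eqref{euler} near the support of $\alpha_0$. Choose $a$ so that all these supports lie in $r<a$.

Two properties of \eqref{sys} will be used, for both exact and formal solutions. Since $A^i=0$ when $W=0$, the solution stays zero at points outside the supports of $\chi$, $\mathsf{k}$ and the data. Since $D\alpha$ is a multiple of $\alpha$, the support and the sign of $\alpha$ are carried along by the flow.

\emph{Step 2: the formal solution.} Write
\[
S^{00}=\sigma,\qquad S^{0i}=\ep\sigma^i,\qquad S^{ij}=\ep^2\sigma^{ij},\qquad\bs=(\sigma,\sigma^i,\sigma^{ij}),
\]
and put $\cC^0=\ep^{-1}\nabla_\mu S^{\mu0}$ and $\cC^i=\ep^{-2}\nabla_\mu S^{\mu i}$. For the fluid, $\bs$ is a smooth function of $(\ep,W,h)$. At $\ep=0$ and $h=0$ it equals $(\varrho,\varrho v^i,\varrho v^iv^j+p\delta^{ij})$.

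The aim is to find past-stationary coefficients $\bs_n$ for $t\le t_*$, and coefficients $W_n$ for $0\le t\le t_*$, with three properties. The formal series $\cC$, computed with the field $\bar h$ of the source $\sum\ep^n\bs_n$, is to vanish at all times. For $t\ge0$, equation \eqref{sys} is to hold formally. For $t\ge0$ also, $\bs$ is to be the formal series of the fluid.

The coefficient $\bs_n$ first enters \eqref{iter} through $S_n^{00}=\sigma_n$ in $\cN_{(n+2)}$. The leading post-Newtonian term of its retarded integral is the Poisson integral. Hence
\begin{equation}\label{lead}
\bar h_{n+2}^{\mu\nu}=-4U[\sigma_n]\,\delta_0^\mu\delta_0^\nu+\text{terms determined by }\bs_0,\dots,\bs_{n-1}.
\end{equation}
With \eqref{chr}, the equation $\cC_n=0$ becomes
\begin{equation}\label{cons}
\partial_t\sigma_n+\partial_i\sigma_n^i=f_n,\qquad
\partial_t\sigma_n^i+\partial_j\sigma_n^{ij}=\mathcal{G}^i_n+f_n^i .
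\end{equation}
Here $\mathcal{G}_0^i=\sigma_0\partial_iU[\sigma_0]$ and $f_0=f_0^i=0$. For $n\ge1$,
\[
\mathcal{G}_n^i=\sigma_n\partial_iU[\sigma_0]+\sigma_0\partial_iU[\sigma_n],
\]
and $f_n$ and $f_n^i$ are determined by the lower coefficients. They are past-stationary and have compact support in $r<a$.

Suppose that the lower coefficients have been found. Then
\begin{equation}\label{compat}
\int f_n\,\dif^3\bx=\int f_n^i\,\dif^3\bx=\int x^{[i}f_n^{j]}\,\dif^3\bx=0\qquad\text{for }t\le-1 .
\end{equation}
To see this, temporarily set $\bs_j=0$ for $j\ge n$, so that $\cC=-\ep^n(f_n,f_n^i)+\cdots$. For $t\le-1$ the coefficients $\bar Z_j$ of $\partial_\mu\bar h^{\mu\nu}$ tend to zero at infinity. In \eqref{gauge}, every term in $Z$ other than $\triangle Z$ carries a factor $\ep^2$. Induction on $j$ and Liouville's theorem therefore give $\bar Z_j=0$ for $j<n+3$, and then
\[
\triangle\bar Z^0_{n+3}=-16\pi Gf_n,\qquad\triangle\bar Z^i_{n+4}=-16\pi Gf_n^i .
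\]
On the other hand $\triangle\bar Z_j^\nu=\partial_i\bar\cN_j^{i\nu}$, where $\bar\cN_j$ is symmetric and is $\cO(r^{-4}\log^Pr)$ for $t\le-1$. The divergence theorem now gives \eqref{compat}.

At order zero, \eqref{sys} is satisfied by $W_0$. At order $n\ge1$ it is a linear symmetric hyperbolic system for $W_n$. By \eqref{lead}, it contains a known source and the single nonlocal term $\chi\nabla U[m\alpha_0^{m-1}\alpha_n]$, which is bounded on every $H^k$. It therefore has a smooth solution on $[0,t_*]$ with data
\[
W_n(0)=(0,\chi V_n),
\]
where $V_n$ is any constant vector, polynomial in $\lambda$. This defines $\bs_n$ for $t\ge0$.

By \eqref{div}, $\cC$ is a combination of the residuals of \eqref{euler}, with coefficients that are smooth down to $\ep=0$. Each $\alpha_j$ is supported within the support of $\alpha_0$, so the modifications made in Step 1 do not affect $\cC$. Hence \eqref{cons} holds for $t\ge0$.

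By \eqref{compat} and Lemma \ref{lemX} of Appendix \ref{appD}, $\bs_n$ extends to a past-stationary solution of \eqref{cons}, provided that $\int\sigma_n^i\,\dif^3\bx$ has a prescribed value at $t=0$. For $n=0$ this value is zero, which is the hypothesis on the momentum. For $n\ge1$ the integral is $V_n^i\int\alpha_0^m\,\dif^3\bx$ plus known terms, so exactly one choice of $V_n$ meets the condition. This completes the induction.

\emph{Step 3: the coordinate condition.} Let $\theta$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Form the Borel sums
\[
\bs^*=\sum\theta(\ep/\ep_n)\,\ep^n\bs_n,\qquad W^*=\sum\theta(\ep/\ep_n)\,\ep^nW_n ,
\]
with $\ep_n\to0$ so rapidly that the sums have the given asymptotic expansions. The corresponding source $S^*$ is admissible. Let $h^*$ be the solution given by Theorem \ref{thm1}.

By \eqref{bnear} and Step 2, $\nabla_\mu S^{*\mu\nu}=\cO(\ep^\infty)$. For $t\ge0$ the same is true of the residual of $(h^*,W^*)$ in \eqref{sys}, and of $S^*-S(\ep,W^*,h^*)$. These quantities vanish for $r\ge a$, and the bounds hold for all their derivatives.

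The argument that proved \eqref{compat} now shows that every $\bar Z_j$ vanishes for $t\le-1$. At those times $\bar h_j=h_{(j)}$, so \eqref{main} gives $\|Z^*(-1)\|_k=\cO(\ep^\infty)$ for every $k$. The right hand side of \eqref{gauge} has $H^k$ norm at most $C\ep\|\partial Z^*\|_k+\cO(\ep^\infty)$. Lemma \ref{lemE} and an integration in time then give
\begin{equation}\label{Zsmall}
\|Z^*\|_k+\|\partial Z^*\|_k=\cO(\ep^\infty)\qquad\text{for }t\le t_* .
\end{equation}
By the finite speed of propagation, $\partial_0Z^*=0$ for $r\ge a+2(t+1)/\ep$.

\emph{Step 4: the constraints.} By \eqref{LL}, the constraint equations are $\mathcal{K}^\nu=0$, where
\begin{equation}\label{con}
\mathcal{K}^\nu=\partial_j\partial_\sigma(\gog^{j\sigma}\gog^{0\nu}-\gog^{0\sigma}\gog^{j\nu})+\partial h*\partial h-16\pi G\ep^2|g|S^{0\nu}.
\end{equation}
Fix $W=W^*$ at $t=0$. Then $\mathcal{K}$ is a Lipschitz map from small data $(h,\partial_0h)\in\cD^k\times H^k$ into $\triangle\cD^k$.

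For the data of $h^*$, it equals $E^{0\nu}+\cO(\ep^\infty)$. By \eqref{E}, $E^{0\nu}$ consists of spatial divergences, products $\partial h^**Z^*$, and the term $-\gog^{*00}\partial_0Z^{*\nu}$. The last of these is supported in $r\le C/\ep$. So \eqref{Zsmall} shows that $\mathcal{K}=\cO(\ep^\infty)$ in $\triangle\cD^k$.

Now take the data
\[
h^{ij}=h^{*ij},\qquad\partial_0h^{ij}=\partial_0h^{*ij},\qquad h^{0\nu}=h^{*0\nu}+\varphi^\nu,\qquad\partial_0h^{0\nu}=-\partial_jh^{j\nu},
\]
which satisfy $Z=0$. For $\varphi=0$ they differ from the data of $h^*$ only by $Z^*$, so $\mathcal{K}(0)=\cO(\ep^\infty)$.

When $Z=0$, the part of the first term of \eqref{con} that is linear in $h$ is $\triangle h^{0\nu}+\partial_j\partial_0h^{j\nu}$. The second of these terms does not depend on $\varphi$. Hence $\mathcal{K}(\varphi)-\triangle\varphi$ has Lipschitz constant $\cO(\ep)$ on the ball of radius $\ep$ in $\cD^k$. The map $\varphi\mapsto\varphi-\triangle^{-1}\mathcal{K}(\varphi)$ is therefore a contraction of that ball. Its fixed point solves the constraints, is $\cO(\ep^\infty)$ in $\cD^k$, and is smooth by elliptic regularity.

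\emph{Step 5: the evolution.} Solve \eqref{relax} and \eqref{sys} together, with these data and with $S=S(\ep,W,h)$. They form a symmetric hyperbolic system for $(h-h(0),\partial h,W)$, so the local theory of \cite{Kato} applies. Put
\[
\psi=\ep^{-2}(h-h^*),\qquad w=W-W^*,\qquad d=\|\partial\psi\|_k+\|w\|_k ,
\]
so that $d(0)=\cO(\ep^\infty)$. Work on an interval on which $d\le1$.

In $r\le a$, the functions $W^*$ and $\ep^{-2}h^*$ are bounded with all their derivatives, by \eqref{bnear} and \eqref{lead}. Subtracting the equations \eqref{sys} for $W$ and $W^*$ gives
\[
\|A^0\partial_tw+A^i\partial_iw\|_k\le Cd+\cO(\ep^\infty).
\]
The coefficients have bounded first derivatives, since $\partial_th=\ep^{-1}\partial_0h$ is bounded. The usual energy estimate therefore gives
\begin{equation}\label{west}
\|w(t)\|_k^2\le C\int_0^td^2\,\dif t'+\cO(\ep^\infty),\qquad\|\partial_tw\|_{k-1}\le Cd+\cO(\ep^\infty).
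\end{equation}

The field difference satisfies $\gog^{\rho\sigma}\partial_{\rho\sigma}\psi=f+f_{\rm c}$. Here $\|f\|_k\le C\ep d+\cO(\ep^\infty)$, as in Theorem \ref{thm1}, and
\[
f_{\rm c}=16\pi G\big[|g|S(\ep,W,h)-|g^*|S(\ep,W^*,h^*)\big].
\]
The term $f_{\rm c}$ has no small factor, and treating it like $f$ would give a growth rate that diverges as $\ep\to0$. It is, however, supported in $r\le a$, and the chain rule with \eqref{west} gives $\|\partial_tf_{\rm c}\|_{k-1}\le Cd+\cO(\ep^\infty)$. Lemma \ref{lemE} is designed for such a term. Together with \eqref{west} it yields
\[
d(t)^2\le C\int_0^td^2\,\dif t'+\cO(\ep^\infty).
\]
Hence $d=\cO(\ep^\infty)$, and the solution exists up to $t_*$. Smoothness and the bounds on time derivatives follow as in Theorem \ref{thm1}.

Since $W\to W_0$, the support of $\alpha$ stays in the region where \eqref{sys} coincides with \eqref{euler}. So $\nabla_\mu S^{\mu\nu}=0$ exactly, and \eqref{gauge} is homogeneous. At $t=0$ we have $Z=0$ and $0=\mathcal{K}^\nu=E^{0\nu}=-\gog^{00}\partial_0Z^\nu$. Therefore $Z=0$ throughout, and the Einstein equations hold. This proves Theorem \ref{thm2}.

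As an application, consider the spatial components of \eqref{hfar} at fixed $\bX$. Since $h_\ext=\cO(\ep^3)$, the first term is $\cO(\ep^6)$ up to logarithms. The series $\bar\tau^{ij}$ starts at order zero, so the only larger contribution comes from the leading term with $l=0$, which involves $\int\bar\tau_0^{ij}\,\dif^3\bx$. The equation $\bar Z=0$ gives
\[
\partial_t\sigma_0+\partial_i\sigma_0^i=0,\qquad\partial_t\sigma_0^i+\partial_j\bar\tau_0^{ij}=0 .
\]
Also $\bar\tau_0^{ij}=\cO(r^{-4}\log^Pr)$. Two integrations by parts show that the integral equals $\tfrac12\ddot I^{ij}$, where $I^{ij}=\int\sigma_0x^ix^j\,\dif^3\bx$. Hence the exact solutions of Theorem \ref{thm2} satisfy
\begin{equation}\label{quad}
h^{ij}=-\frac{2G}{c^4r}\,\ddot I^{ij}(t-r/c)+\cO\big(c^{-6}(\log c)^P\big)
\end{equation}
for $r/c$ in any compact subset of $(0,\infty)$. The displayed term is of order $c^{-5}$. For $t\ge r/c$ it involves only the quadrupole moment of the given Newtonian solution. An estimate for the quadrupole formula has been obtained for Vlasov matter, under assumed bounds on the solution, in \cite{AAK}.

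\section{Conclusions}
The matched expansions \eqref{hnear} and \eqref{hfar} are asymptotic to exact solutions at every order, with errors bounded by \eqref{bnear} and \eqref{bfar}. This holds for the relaxed equations with any admissible source. It also holds for the full Einstein--Euler equations, for a family of solutions about each Newtonian motion of the class described in Theorem \ref{thm2}. The existence of the two expansions, their structure in powers and logarithms, and the matching condition all follow from the single property \eqref{map} of the retarded integral, together with energy estimates.

The results have definite limits. They concern a fixed interval of Newtonian time, and give no information about null infinity or about the much longer time of an inspiral. No convergence of the series is claimed. The fluid bodies have the smooth boundaries of the Makino class, which excludes static stars of finite radius. The past history constructed in Section \ref{fluid} is a device for selecting the initial data, and is not required to satisfy an energy condition. The exact Einstein--Euler solution is defined only for $t\ge0$. It is free of incoming radiation in the sense that it differs from a past-stationary field by less than every power of $1/c$.

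\renewcommand{\appendixname}{APPENDIX}
\appendix
\renewcommand{\theequation}{\Alph{section}.\arabic{equation}}

\section{THE RETARDED INTEGRAL\label{appA}}
In this appendix $\theta$ is the cutoff of Section \ref{fluid}. A function is called flat on a set if all its derivatives vanish there.

\begin{lem}\label{lemRet}
The operator $\Ret$ maps $\xi^3\cB_{\rm d}$ into $\xi\cB_{\rm d}$, and $\xi^3\cB_{\rm s}$ into $\xi\cB_{\rm s}$.
\end{lem}
\begin{proof}
Let $f\in\xi^3\cB_{\rm d}$. The source will be removed first at the corner and then at each face.

In the coordinates \eqref{corner}, the Taylor series of $f$ at the corner consists of terms
\[
\lambda^p(\log r)^qX^is^j\varphi(\bn,t)=\lambda^p\ep^i\,r^{i-j}(\log r)^q\varphi ,
\]
with $i\ge0$, $j\ge3$, and $p$ and $q$ bounded. Let $M(z)=[z(z+1)+\triangle_{S^2}]^{-1}$. This is a meromorphic family of operators on $C^\infty(S^2)$, which acts on harmonics of order $l$ as $1/[(z-l)(z+l+1)]$. With $b=i-j$, put
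\[
w_k=\FP_{B=0}\partial_B^q\Big\{r^{B+b+2k+2}M(B+b+2)M(B+b+4)\cdots M(B+b+2k+2)\varphi\Big\}.
\]
Then $\triangle w_0=r^b(\log r)^q\varphi$ and $\triangle w_k=w_{k-1}$. So $\sum_k\ep^{2k}\partial_t^{2k}w_k$ formally solves the wave equation with source $r^b(\log r)^q\varphi$.

Since $l$ and $-l-1$ have opposite parity, at most one factor $M$ is singular at $B=0$ on any given harmonic. The degree of $w_k$ in $\log r$ is therefore at most $q+1$, for all $k$. Apart from logarithms, the $k$th term multiplied by $\ep^i$ is proportional to $X^{i+2k}s^{j-2}$, so each monomial receives finitely many contributions. By Borel's lemma there is a $\phi_0\in\xi\cB_{\rm d}$ whose Taylor series at the corner is the complete formal solution. Then $\Ret\Box\phi_0=\phi_0$, and $f-\Box\phi_0$ has coefficients that are flat at the corner.

Write $f-\Box\phi_0=f_1+f_2$, by multiplying by $\theta(\zeta/\xi)$ and $1-\theta(\zeta/\xi)$. The derivatives of these factors grow only like inverse powers of the distance to the corner. Hence $f_1$ and $f_2$ have smooth coefficients, flat on $\xi=0$ and on $\zeta=0$ respectively.

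The function $f_1$ is a polynomial in $\lambda$. Its coefficients $g(\bx,t,\ep)$ are smooth for $\ep\ge0$, and all their derivatives decrease rapidly in $\bx$, uniformly in $(t,\ep)$. Consider
\begin{equation}\label{A1}
\int\dif^3\by\,\frac{g(\by,t-\ep|\bx-\by|,\ep)}{|\bx-\by|}.
\end{equation}
Taking $\by-\bx$ as the variable of integration shows that this is smooth in $(\bx,t,\ep)$, and so is smooth on $\mathcal{Q}$ where $\xi>0$. For $r\ge1$, insert the factors $\theta(4y/r)$ and $1-\theta(4y/r)$. The first part is
\[
s\int\dif^3\by\;\theta(4sy)\,\frac{g(\by,\,t-X|\bn-s\by|,\,Xs)}{|\bn-s\by|}.
\]
Here $|\bn-s\by|\ge1/2$, and each derivative in $(X,s,\bn,t)$ costs at most a power of $y$. This part is therefore $s$ times a smooth function. In the second part $y\ge r/4$, so after the same change of variable all its derivatives in $(\bx,t,\ep)$ decrease rapidly in $r$. Derivatives in $(X,s,\bn)$ are combinations of these with polynomially bounded coefficients, so this part is smooth and flat at $s=0$. Hence $\Ret f_1\in\xi\cB_{\rm d}$.

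In $f_2$, substitute $\xi=\ep/\zeta$. A smooth function of polar coordinates that is flat at the origin is smooth in Cartesian coordinates. It remains so when multiplied by $\zeta^{-3}$ or by powers of $\log\zeta$. So $f_2$ is $\ep^3$ times a polynomial in $\lambda$ whose coefficients $g(\bX,t,\ep)$ are smooth for $\ep\ge0$. Now
\[
\Ret(\ep^3g)=-\frac{\ep}{4\pi}\int_{Y\le t_*+1}\frac{\dif^3\bY}{Y}\,g(\bX+\bY,t-Y,\ep),
\]
which is $\ep=\xi\zeta$ times a smooth function of $(\bX,t,\ep)$. Hence $\Ret f_2\in\xi\cB_{\rm d}$.

For $f\in\xi^3\cB_{\rm s}$ the retarded integral is the convergent Poisson integral. Only $i=k=0$ occurs in the first step, and Borel's lemma in $s$ alone gives $\phi_0\in\xi\cB_{\rm s}$. This tends to zero at infinity, so $\triangle^{-1}\triangle\phi_0=\phi_0$. The remaining source decreases rapidly, and the treatment of \eqref{A1} applies with $g$ independent of $t$ and $\ep$.
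\end{proof}

\section{EXPANSION OF TWO-SCALE INTEGRALS\label{appB}}
\begin{lem}\label{lemSAL}
Let $\Phi(X,s)$ be smooth with compact support in $[0,\infty)^2$. Let its Taylor series in the two variables be $\sum X^i\Phi_i(s)$ and $\sum s^j\Phi^j(X)$. Put $X=\ep r$, $s=1/r$ and $\dif\mu=r^2(\log r)^q\dif r$. Then
\[
\int_0^\infty\Phi\,\dif\mu\sim\sum_i\Pf\!\int_0^\infty X^i\Phi_i\,\dif\mu+\sum_j\Pf\!\int_0^\infty s^j\Phi^j\,\dif\mu .
\]
\end{lem}
\begin{proof}
The terms on the right are $\ep^i$ and $\ep^{j-3}$ times polynomials in $\lambda$. Fix $N$ and work modulo $\cO(\ep^{N/2-3}|\lambda|^{q+1})$. Split the range at $b=\ep^{-1/2}$. Below $b$ we have $X\le\ep^{1/2}$, and above it $s\le\ep^{1/2}$. The left hand side is therefore
\[
\sum_{i<N}\int_0^bX^i\Phi_i\,\dif\mu+\sum_{j<N}\int_b^\infty s^j\Phi^j\,\dif\mu .
\]
Extending each integral to $(0,\infty)$ adds
\[
\sum_{i<N}\Pf\!\int_b^\infty X^i\Phi_i\,\dif\mu+\sum_{j<N}\Pf\!\int_0^bs^j\Phi^j\,\dif\mu .
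\]
Expand $\Phi_i$ and $\Phi^j$ with remainders of order $N+3$. The remainders give convergent integrals that are negligible. A monomial $X^is^j$ contributes $\cO(\ep^{(i+j-3)/2}|\lambda|^{q+1})$ to either sum, so only those with $i+j<N$ matter. Each of these occurs in both sums with the same coefficient. Its two contributions add to $\Pf\int_0^\infty X^is^j\,\dif\mu$, which is zero. The added terms are thus negligible, and $N$ is arbitrary.
\end{proof}

The following expansions of the retarded kernel are equivalent to formulae used in \cite{B98,PB,BFN}.

\begin{lem}\label{lemK}
Let $J=\varphi(t-\ep|\bx-\by|)/|\bx-\by|$ with $\varphi$ smooth, and put $\varphi_L=\sum_j\ep^{2j}y_{L,j}\partial_t^{2j}\varphi$.
\begin{enumerate}
\item[(a)] If $\varphi$ vanishes in the remote past, the Taylor series of $J$ in $\bx$ is
\[
\cW\Big[\hat y_L\int_1^\infty\gamma_l(z)\,\varphi(t-\ep yz)\,\dif z\Big].
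\]
\item[(b)] The odd part of the Taylor series of $J$ in $\ep$ is $\cW[\varphi_L]$.
\item[(c)] The Taylor series of $J$ in $\by$ is $\sum_l\frac{(-1)^l}{l!}\hat\partial_L\{\varphi_L(t-\ep r)/r\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Each Taylor coefficient involves finitely many $l$. By the Laplace transform it suffices to take $\varphi=\mathrm{e}^{wt/\ep}$ with $\Re w>0$. Let $i_l$ and $k_l$ be the modified spherical Bessel functions, with $i_0(z)=\sinh z/z$ and $k_0(z)=\mathrm{e}^{-z}/z$. Put $c_l=(2l+1)!!\,\hat n_L\hat n'_L/l!$, which equals $(2l+1)P_l(\bn\cdot\bn')$. The addition theorems are
\[
\frac{\mathrm{e}^{-w|\bx-\by|}}{|\bx-\by|}=w\sum_lc_l\,i_l(wr_<)k_l(wr_>),\qquad
\frac{\sinh w|\bx-\by|}{|\bx-\by|}=w\sum_l(-1)^lc_l\,i_l(wr)i_l(wy),
\]
where $r_<$ and $r_>$ are the lesser and greater of $r$ and $y$. All three statements follow on inserting
\begin{gather*}
\hat\partial_L\frac{\sinh wr}{r}=w^{l+1}\hat n_Li_l(wr),\qquad
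\hat\partial_L\frac{\mathrm{e}^{-wr}}{r}=(-1)^lw^{l+1}\hat n_Lk_l(wr),\\
\sum_jw^{2j}y_{L,j}=(2l+1)!!\,w^{-l}\hat n'_L\,i_l(wy),\\
\hat y_L\int_1^\infty\gamma_l(z)\mathrm{e}^{-wyz}\dif z=(-1)^{l+1}(2l+1)!!\,w^{-l}\hat n'_L\,k_l(wy).\qedhere
\end{gather*}
\end{proof}

\section{THE ENERGY ESTIMATE\label{appC}}
The second source in the following lemma is not charged a factor $1/\ep$. It plays the part of the subtraction of the Newtonian potential in \cite{O07,O09}.

\begin{lem}\label{lemE}
Let $k\ge3$, and suppose that $h\in\cD^k$ with $\|\partial h\|_k\le C_0\ep$ on a subinterval of $[-1,t_*]$ starting at $t_1$. Let $\psi(t)\in\cD^k$, with $\partial\psi$ continuous in $H^k$, satisfy
\[
\gog^{\rho\sigma}\partial_{\rho\sigma}\psi=f+f_{\rm c},
\]
where $f_{\rm c}=0$ for $r\ge a$. Then for small $\ep$,
\[
\|\partial\psi(t)\|_k^2\le C\Big\{\|\partial\psi(t_1)\|_k^2+\|f_{\rm c}(t_1)\|_{k-1}^2+\int_{t_1}^t\big(\ep^{-2}\|f\|_k^2+\|\partial_tf_{\rm c}\|_{k-1}^2\big)\dif t'\Big\}.
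\]
\end{lem}
\begin{proof}
Divide the equation by $-\gog^{00}$. This changes the right hand side of the estimate by at most a constant factor, because $\|\partial_th\|_k\le C_0$ and
\begin{equation}\label{C1}
\|f_{\rm c}(t)\|_{k-1}\le\|f_{\rm c}(t_1)\|_{k-1}+\int_{t_1}^t\|\partial_tf_{\rm c}\|_{k-1}\dif t' .
\end{equation}
The operator becomes $-\partial_0^2+2b^i\partial_0\partial_i+c^{ij}\partial_{ij}$. Define
\[
\mathcal{E}=\frac12\sum_{|I|\le k}\int\big(|\partial_0\nabla^I\psi|^2+c^{ij}\partial_i\nabla^I\psi\,\partial_j\nabla^I\psi\big)\dif^3\bx,\qquad
\langle\psi,w\rangle=\sum_{|I|\le k}\int\nabla^I\psi\,\nabla^Iw\,\dif^3\bx .
\]
Then $\mathcal{E}$ is comparable with $\|\partial\psi\|_k^2$. Apply $\nabla^I$ to the equation, multiply by $-\partial_t\nabla^I\psi$ and integrate. The commutators and the derivatives of the coefficients contribute at most $C\ep^{-1}\|\partial h\|_k\mathcal{E}\le C\mathcal{E}$. Hence
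\[
\frac{\dif}{\dif t}\big(\mathcal{E}+\langle\psi,f_{\rm c}\rangle\big)\le C\mathcal{E}+C\ep^{-2}\|f\|_k^2+\langle\psi,\partial_tf_{\rm c}\rangle .
\]
For $w$ supported in $r\le a$ we have $|\langle\psi,w\rangle|\le C\|\nabla\psi\|_k\|w\|_{k-1}$. This follows from one integration by parts when $|I|=k$, and from \eqref{sob} when $I=0$. Now integrate in time, use
\[
|\langle\psi,f_{\rm c}\rangle|\le\tfrac12\mathcal{E}+C\|f_{\rm c}\|_{k-1}^2
\]
together with \eqref{C1}, and apply Gronwall's inequality.
\end{proof}

\section{EXTENSION OF A SOURCE TO THE PAST\label{appD}}
All sources in this appendix are smooth and have compact spatial support in the ball $r<a$. Integrals are over space unless otherwise shown, and the index $n$ of \eqref{cons} is dropped.

\begin{lem}\label{lemX}
Let $f$ and $f^i$ be past-stationary and satisfy \eqref{compat}. A solution of \eqref{cons} on $[0,t_*]$, with $\sigma^{ij}$ symmetric, extends to a past-stationary solution if
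\begin{equation}\label{D1}
\int\sigma^i\Big|_{t=0}=\int_{-1}^0\dif t\int f^i-\int x^if\,\Big|_{t=-1}.
\end{equation}
\end{lem}
\begin{proof}
Bogovskii's operator \cite{Bog} is a continuous linear map that takes any test function on the ball with zero integral to a test vector field with that divergence.

It also gives a linear symmetric solution of $\partial_j\Sigma^{ij}=k^i$ whenever $\int k^i=\int x^{[i}k^{j]}=0$. First solve $\partial_jA^{ij}=k^i$. Then $\int A^{[ij]}=0$, so $A^{[ij]}=\partial_pC^{ijp}$ with $C$ antisymmetric in its first two indices. The Belinfante combination
\[
\Sigma^{ij}=A^{ij}-\partial_p(C^{ijp}-C^{ipj}-C^{jpi})
\]
is symmetric and has the same divergence as $A$.

The force $\mathcal{G}^i$ has zero resultant and zero moment, by the symmetry of the Newtonian kernel. On $[0,t_*]$ the moments
\[
\mu=\int\sigma,\qquad\mu^i=\int x^i\sigma,\qquad\pi^i=\int\sigma^i,\qquad\pi^{ij}=\int x^{[i}\sigma^{j]}
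\]
therefore satisfy
\[
\dot\mu=\int f,\qquad\dot\mu^i=\pi^i+\int x^if,\qquad\dot\pi^i=\int f^i,\qquad\dot\pi^{ij}=\int x^{[i}f^{j]} .
\]
Use these equations to continue the moments to $t<0$. By \eqref{compat} and \eqref{D1}, all of them are constant for $t\le-1$.

Extend $\bs$ to $t<0$ in any smooth past-stationary way, and let $\vartheta(r)\ge0$ be a fixed nonzero test function on the ball. Make the following corrections in turn.
\begin{enumerate}
\item Add $(c_0(t)+c_i(t)x^i)\vartheta$ to $\sigma$, so that it has the moments $\mu$ and $\mu^i$.
\item The defect in the first equation of \eqref{cons} now has zero integral. Remove it by adding a Bogovskii term to $\sigma^i$. The first moment of that equation then shows that $\int\sigma^i=\pi^i$.
\item Add $\Omega^{ij}(t)x^j\vartheta$ to $\sigma^i$, with $\Omega$ antisymmetric, so that it has the moment $\pi^{ij}$. This changes neither its divergence nor its integral.
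\item The defect in the second equation of \eqref{cons} now has zero resultant and zero moment. Remove it by adding the symmetric solution $\Sigma^{ij}$ to $\sigma^{ij}$.
\end{enumerate}
Each correction is linear in a smooth defect that vanishes for $t\ge0$ and is constant for $t\le-1$. The result is therefore smooth and past-stationary, and is unchanged for $t\ge0$.
\end{proof}

\end{document}
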